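\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\nun}{\operatorname{nu}}
\def\ge{\geqslant}
\def\le{\leqslant}

\title{Orders of finite groups of birational selfmaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

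\begin{document}

\begin{abstract}
We show that the largest order of a finite group of birational selfmaps
of a rationally connected $n$-fold over $\Q$ is $n^{\Theta(n)}$.
Over number fields of degree at most $D$ it is
$n^{\Theta(n)}(D\log\log D)^n$, and we compute it exactly when $D$ is
large compared to $n$. This gives a quantitative form of the theorem of
Prokhorov and Shramov on finite groups of automorphisms of finitely
generated fields.
\end{abstract}

\maketitle

Ground fields have characteristic zero, and varieties are geometrically
integral. The letter $C$ stands for effectively computable absolute
constants, which may change from line to line. Similarly, $c(n)$ stands
for effectively computable constants depending only on $n$.

\section{Introduction}
\label{section:intro}

For a variety $X$ over a field $\Bbbk$, let $b(X)$ be the supremum of
the orders of finite subgroups in the group $\Bir(X)$ of its birational
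selfmaps over $\Bbbk$. Yu.\,Prokhorov and C.\,Shramov proved that $b(X)$
is finite if $\Bbbk$ is finitely generated over $\Q$
(see \cite[Theorem~1.4]{PS}). They assumed boundedness of terminal Fano
varieties, which was later established by C.\,Birkar~\cite{Birkar}.
Boundedness is used to control the fibers of the maximal rationally
connected fibration, and it gives no explicit estimate. So the following
problem, which for $X=\P^n$ goes back to J.-P.\,Serre, is not settled by
their proof.

\begin{question}[{cf.~\cite[\S6]{Serre}}]
\label{question:Serre}
How large can $b(X)$ be for a rationally connected variety $X$, in terms
of its dimension and of the field $\Bbbk$?
\end{question}

Serre found a sharp multiplicative bound for $\P^2$ in~\cite{Serre}, and
A.\,Zaitsev recently gave an explicit bound for $\P^3$ over $\Q$
in~\cite{Zaitsev}. In arbitrary dimension there are explicit results on
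$p$-groups, due to J.\,Xu~\cite{Xu}, J.\,Koll\'ar and
Z.\,Zhuang~\cite{KZ}, and O.\,Haution~\cite{Haution}. They do not
bound the primes that occur.

\begin{definition}
Let $D(\Bbbk)$ be the degree of the largest subfield of $\Bbbk$ that is
an abelian extension of $\Q$. We denote by $B(n,D)$ the supremum of
$b(X)$ over all rationally connected varieties $X$ of dimension $n$ over
all fields $\Bbbk$ with $D(\Bbbk)\le D$. We also put
$$
w(D)=\max\{N\mid \varphi(N)\le 2D\},
$$
where $\varphi$ is the Euler function.
\end{definition}

The number $D(\Bbbk)$ is finite for every finitely generated field. One
has $w(1)=6$, and the classical estimates of Mertens and Landau give
\begin{equation}\label{eq:w}
C^{-1}D\log\log(D+2)\le w(D)\le CD\log\log(D+2).
\end{equation}
(For the lower bound, take $N$ to be a product of the first few primes
and a power of $2$.) Our first result determines the growth of $B(n,D)$
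in both variables simultaneously.

\begin{theorem}\label{theorem:main}
There is an effectively computable absolute constant $C$ with the
following properties.
\begin{itemize}
\item[(i)] For all positive integers $n$ and $D$ one has
$$
2^n\,n!\cdot w(D)^n\le B(n,D)\le (n+1)^{Cn}\cdot w(D)^n.
$$
The lower bound is realized by a group of birational selfmaps of $\P^n$
over a number field of degree at most $D$.
\item[(ii)] Let $X$ be any variety over a field $\Bbbk$ with
$D(\Bbbk)\le D$. Let $X\dashrightarrow X_{\nun}$ be its maximal
rationally connected fibration, and put $r=\dim X-\dim X_{\nun}$. Then
$$
b(X)\le (r+1)^{Cr}\cdot w(D)^r\cdot b(X_{\nun}).
$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{corollary:Q}
The largest order of a finite group of automorphisms of the field
$\Q(x_1,\ldots,x_n)$ lies between $12^n\,n!$ and $(n+1)^{Cn}$.
\end{corollary}

Our second result gives the optimal bound when the field is large. Let
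$f(n)$ be the largest order of a finite subgroup of $\GL_n(\Z)$. It equals
$2^n\,n!$ for large $n$ (see~\cite{Friedland}). Let $\zeta_N$ denote a
primitive $N$-th root of unity.

\begin{theorem}\label{theorem:exact}
For every $n\ge 1$ there is an effectively computable number $D_0(n)$
with the following properties.
\begin{itemize}
\item[(i)] If $D\ge D_0(n)$, then $B(n,D)=f(n)\,w(D)^n$.
\item[(ii)] If $N\ge D_0(n)$ is even, then the maximum of $b(X)$ over
rationally connected varieties of dimension $n$ over $\Q(\zeta_N)$
equals $f(n)\,N^n$.
\end{itemize}
Both maxima are attained for $X=\P^n$.
\end{theorem}

For a fixed variety of any type we obtain a polynomial bound in the
degree of the field.

\begin{corollary}\label{corollary:growth}
Let $X$ be a variety of dimension $n$ over a number field $\Bbbk$. There
is a constant $c_X$ such that for every finite extension
$L\supset\Bbbk$ with $[L:\Q]=D$ one has
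$$
b(X_L)\le c_X\big(D\log(D+1)\big)^n.
$$
\end{corollary}

The example of $\P^n$ shows that the exponent $n$ cannot be lowered.

\begin{remark}
The proofs do not use boundedness of Fano varieties. They do use the
Minimal Model Program and the classification of finite simple groups. We
do not find the best value of $C$, and we do not give an explicit bound
for the factor $b(X_{\nun})$; see~\S\ref{section:discussion}.
\end{remark}

The paper is organized as follows. In~\S\ref{section:groups} we collect
facts about finite groups and about sums of units modulo $N$.
In~\S\ref{section:fibrations} we split a rationally connected variety
with a finite group action into a tower of fibrations whose fibers have
small Hilbert functions. In~\S\ref{section:places} we study nilpotent
groups acting on such fibers. In~\S\ref{section:abelian} we reduce the
problem to abelian groups, and bound these by comparing the Hilbert
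function with the Galois action on characters.
Theorem~\ref{theorem:main} and the two corollaries are proved
in~\S\ref{section:main}, and Theorem~\ref{theorem:exact}
in~\S\ref{section:exact}. The remaining questions are stated
in~\S\ref{section:discussion}.

\section{Finite groups}
\label{section:groups}

A \emph{section} of a group is a quotient of one of its subgroups. We
call a normal abelian subgroup of a finite group $H$ \emph{semisimple}
if it is a direct sum of irreducible $H$-modules.

\begin{lemma}\label{lemma:groups}
Let $G$ be a finite group, and let $n$ and $J$ be positive integers.
Suppose that every section $H$ of $G$ has the following properties.
\begin{itemize}
\item[(a)] If $H$ is an elementary abelian $2$-group, then its rank is at
most $2n$.
\item[(b)] If $H$ is nilpotent, then it has an abelian subgroup of index
at most $J$.
\item[(c)] If $A\subset H$ is a semisimple normal abelian subgroup, and
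the image $Q$ of $H$ in $\Aut(A)$ is abelian, then $|Q|\le J$.
\end{itemize}
Then $G$ has an abelian subgroup of index at most $(n+1)^{Cn}J^{69}$.
\end{lemma}

\begin{proof}
We write $F(H)$ and $\Phi(H)$ for the Fitting and Frattini subgroups of
$H$. If $H$ is solvable, then $F(H)/\Phi(H)$ is a faithful completely
reducible $H/F(H)$-module by a theorem of Gasch\"utz, and
$|H|\le|F(H)|^4$ by the P\'alfy--Wolf bound (see \cite[\S1, \S3]{MW}).

Let $R$ be the solvable radical of $G$, and put $F=F(R)$. By Clifford's
theorem, the nilpotent group $F(R/F)$ acts completely reducibly on
$F/\Phi(R)$. So it acts on the $p$-part of this module through a group
of order prime to $p$, and all its subgroups act completely reducibly as
well. By~(b) it has an abelian subgroup of index at most $J$, and by~(c)
this subgroup has order at most $J$. Hence $|R/F|\le J^8$.

The socle of $G/R$ is a product of non-abelian simple groups
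$S_1,\ldots,S_t$, and $G/R$ embeds into its automorphism group. By~(a)
we have $t\le 2n$. Since every $S_i$ is generated by two elements,
$$
|G/R|\le (2n)!\cdot\prod|S_i|^2.
$$
We estimate the factors according to their type.

The sporadic groups and the Tits group contribute at most $C^n$ to
$\prod|S_i|$. An alternating group of degree $k\ge 5$ contains an
elementary abelian $2$-group of rank at least $k/4$. So the degrees of
the alternating factors add up to at most $8n$, and these factors
contribute at most $(8n)!$.

A factor $\PSL_2(\F_q)$ with $q\ge 7$ contains a subgroup
$\F_q\rtimes Q_q$, where $Q_q$ is cyclic, acts faithfully, and has order
$(q-1)/\gcd(2,q-1)\ge\sqrt q$. Applying~(c) to the product of these
subgroups, we see that such factors contribute at most $J^6$.

Every other factor $S_i$ is of Lie type, but not of type $A_1$. The order
formulas show that its Sylow subgroup $U_i$ in the defining
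characteristic has $|U_i|\ge|S_i|^{3/8}$. By a theorem of
E.\,Vdovin~\cite{Vdovin}, abelian subgroups of a non-abelian finite
simple group $S\not\simeq\PSL_2(\F_q)$ have order less than $|S|^{1/3}$.
Applying~(b) to $\prod U_i$, we see that these factors contribute at
most $J^{24}$.

Thus $[G:F]\le(n+1)^{Cn}J^{68}$, and it remains to apply~(b) to $F$.
\end{proof}

The next two lemmas are responsible for the dependence on the field.

\begin{lemma}\label{lemma:sumset}
Let $H\subset(\Z/N\Z)^*$ be a subgroup of index at most $D$. Then the
set $H+H\subset\Z/N\Z$ has at least $N/(Cw(D))$ elements.
\end{lemma}

\begin{proof}
Let $p_1,p_2,\ldots$ be the prime divisors of $N$. Let $D_j$ be the
index of the image of $H$ in $\prod_{i\le j}\F_{p_i}^*$, with $D_0=1$.
Then $D_{j-1}$ divides $D_j$, and $D_j\le D$. Call $p_j$ good if
$D_j=D_{j-1}$, and bad otherwise. There are at most $\log_2D$ bad
primes. If $p_j$ is good, then the above image contains the factor
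$\F_{p_j}^*$. Hence $H$ maps onto the product of the groups $\F_p^*$
over all good $p$.

The proportion of triples $(u_1,u_2,u_3)$ in $(\F_p^*)^3$ with
$u_1+u_2-u_3\ne0$ equals
$$
\theta_p=1-\frac{p-2}{(p-1)^2}
=\Big(1-\frac1p\Big)\Big(1+\frac1{(p-1)^3}\Big).
$$
So the equation $h_1+h_2=h_3+h_4$ has at most
$|H|^3\prod_{p\text{ good}}\theta_p$ solutions in $H$. By the
Cauchy--Schwarz inequality,
$$
|H+H|\ge |H|\prod_{p\text{ good}}\theta_p^{-1}
\ge\frac{N}{CD}\prod_{p\text{ bad}}\Big(1-\frac1p\Big).
$$
By Mertens' theorem the last product is at least $1/(C\log\log(D+2))$.
Now use~\eqref{eq:w}.
\end{proof}

The following argument combines the greedy method of Erd\H{o}s and
Heilbronn~\cite{EH} with the averaging trick of Coulhon and
Saloff-Coste~\cite{CS}.

\begin{lemma}\label{lemma:subsums}
For every $D$ there is a number $\mu$ with $16\le\mu\le Cw(D)$ and the
following property. Let $N\ge2$, and let $H\subset(\Z/N\Z)^*$ be a
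subgroup of index at most $D$ that contains $-1$. Then there is a
sequence of at most $C\frac{\mu}{\log\mu}\log N$ elements of $H$ such
that every element of $\Z/N\Z$ is the sum of a subsequence.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:sumset} we can choose $\mu$ so that always
$|H+H|\ge N/\mu$. If $N\le\mu$, take the element $1$ repeated $N-1$
times. Assume that $N>\mu$.

Consider the Cayley graph of $\Z/N\Z$ with respect to $H$. Its balls of
radius $2$ have at least $N/\mu$ elements. Placing disjoint balls along
a geodesic, we see that a ball of radius $5i+2$ has at least
$\min\{N,(i+1)N/\mu\}$ elements.

Let $\Sigma\subset\Z/N\Z$ be a non-empty set with $|\Sigma|\le N/2$.
Then some ball around $0$ of radius $\rho\le2+10\mu|\Sigma|/N$ has at
least $2|\Sigma|$ elements. Since
$\sum_x|(\Sigma+x)\cap\Sigma|=|\Sigma|^2$, this ball contains an element
$x$ with $|(\Sigma+x)\setminus\Sigma|\ge|\Sigma|/2$. Writing $x$ as a
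sum of at most $\rho$ elements of $H$, we find $h\in H$ with
$$
|(\Sigma+h)\setminus\Sigma|\ge\frac{|\Sigma|}{2\rho}
\ge\min\Big\{\frac{|\Sigma|}8,\ \frac N{40\mu}\Big\}.
$$

Start with $\Sigma=\{0\}$, and repeatedly replace $\Sigma$ by
$\Sigma\cup(\Sigma+h)$. After at most $C(\log N+\mu)$ steps we get a
sequence whose subsums cover more than half of $\Z/N\Z$. Two copies of
it form the required sequence.
\end{proof}

\section{Invariant fibrations}
\label{section:fibrations}

Let $E\subset K$ be fields, and let $V\subset K$ be a non-zero
finite-dimensional $E$-subspace. We denote by $E(V)$ the field generated
over $E$ by the ratios of elements of $V$. We denote by $V^m$ the span
of the products of $m$ elements of $V$.

The next lemma replaces boundedness of Fano varieties. Its proof uses
chains of curves, as in the work of Nadel~\cite{Nadel} and
Campana~\cite{Campana}, and differentiation with respect to parameters,
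as in the work of Ein, K\"uchle and Lazarsfeld~\cite{EKL}. For related
results on fibrations and Seshadri constants see~\cite{HK}
and~\cite{AI}.

\begin{lemma}\label{lemma:Fano}
Let $Z$ be a normal projective variety over a field $k_0$ such that
$1\le\dim Z\le n$ and $-K_Z$ is an ample $\Q$-Cartier divisor. Let a
finite group $G$ act faithfully on the scheme $Z$, compatibly with a
possibly non-trivial action on $k_0$. Put $K=k_0(Z)$. Then there exist
\begin{itemize}
\item a $G$-invariant field $k_0\subset E\subset K$, algebraically closed
in $K$, such that $K$ has transcendence degree $d\ge1$ over $E$,
\item a $G$-invariant $E$-subspace $V\subset K$ with $E(V)=K$,
\end{itemize}
such that for all $m\ge1$ one has
$$
\dim_EV^m\le\binom{4nmd+d}{d}.
$$
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraically closed field of infinite transcendence
degree over $K$. We regard $k_0$-embeddings $x\colon K\to\Omega$ as
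points of $Z(\Omega)$, and call them \emph{generic}. They are smooth
points of $Z_\Omega$, and they are conjugate under $\Aut(\Omega/k_0)$.
So $-K_Z$ has the same Seshadri constant $\varepsilon>0$ at all of them.
Apply the Miyaoka--Mori theorem \cite[Theorem~II.5.8]{Kollar} to a
general complete intersection curve through $x$. It gives a curve
through $x$ of anticanonical degree at most $2n$. Thus
$\varepsilon\le2n$. Let $a$ be the least positive integer with
$(a+1)\varepsilon>2n$. Then $a\varepsilon\le2n$.

\smallskip
\emph{Step 1: the linear system $|-aK_Z|$ is birational.}
Let $\pi\colon Z'\to Z$ be a log resolution, and put
$M=-(a+1)\pi^*K_Z$. Let $\sigma$ be the blow up of two distinct generic
points $x$ and $y$ on $Z'_\Omega$, with exceptional divisors $\Delta_x$
and $\Delta_y$. The Seshadri constants of $M$ at $x$ and $y$ exceed
$2\dim Z$. Hence the divisor
$\sigma^*M-\dim Z\cdot(\Delta_x+\Delta_y)$ is nef and big. By
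Kawamata--Viehweg vanishing, sections of $K_{Z'}+\lceil M\rceil$
separate $x$ and $y$. They push forward to sections of $-aK_Z$. So
$|-aK_Z|$ separates any two generic points, and thus it is birational.

By Hilbert's Theorem~90, the divisor $-aK_Z$ has a non-zero rational
section invariant under the natural action of $G$. Dividing by it, we
identify $H^0(Z,-aK_Z)$ with a $G$-invariant subspace $V'\subset K$ such
that $k_0(V')=K$.

\smallskip
\emph{Step 2: construction of $E$ and $V$.}
Let $\xi\in Z(K)$ be the tautological point. Over the algebraic closure
of $K$ there is an irreducible curve $\Gamma$ through $\xi$ with
\begin{equation}\label{eq:Seshadri}
-K_Z\cdot\Gamma\le2\varepsilon\mult_\xi\Gamma.
\end{equation}
The union of its Galois conjugates is a $K$-irreducible curve in $Z_K$.
The group $G$ acts diagonally on $Z_K=Z\times_{k_0}\operatorname{Spec}K$
and fixes $\xi$. Let $\Gamma_1,\ldots,\Gamma_r$ be the translates of the
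latter curve. All their geometric components pass through $\xi$ and
satisfy~\eqref{eq:Seshadri}.

Every $u\in K$ defines a rational function on $Z_K$ that is regular at
$\xi$, with value $u$. Let $E$ be the field of those $u$ for which this
function equals the constant $u$ on every $\Gamma_i$. It is
$G$-invariant, and $E\ne K$. Suppose that $u\in K$ is algebraic over
$E$, and write its minimal polynomial as $(T-u)\psi(T)$ with
$\psi\in K[T]$. This polynomial annihilates $u|_{\Gamma_i}$, while
$\psi(u|_{\Gamma_i})$ does not vanish at $\xi$. Hence $u\in E$. So $E$
is algebraically closed in $K$, and $d\ge1$. Put $V=E\cdot V'$.

Let $F\subset Z_E$ be the closure of the image of
$\operatorname{Spec}K$. It is a variety of dimension $d$ over $E$ with
function field $K$. From now on we only consider generic points that are
$E$-embeddings. They are smooth points of $F_\Omega$. For such a point
$x$, let $\Gamma_i(x)\subset Z_\Omega$ be the base change of $\Gamma_i$
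by $x$. Call $y$ a \emph{neighbor} of $x$ if $y$ is a point of some
$\Gamma_i(x)$ that is not algebraic over $x(K)$. By the definition of
$E$, the point $y$ is again an $E$-embedding of $K$. In particular,
$\Gamma_i(x)\subset F_\Omega$.

\smallskip
\emph{Step 3: there are generic points $x_0,\ldots,x_e$ with $e\le d$
such that each of them is a neighbor of the previous one, and $x_e$ is
a generic point of $F$ over the field $x_0(K)$.}

Call a closed subset $Y\subset F_\Omega$ \emph{saturated} if it contains
all curves $\Gamma_i(y)$ for all generic points $y$ lying in $Y$. Let
$Y_x$ be the smallest saturated closed subset containing a generic point
$x$. It is invariant under $\Aut(\Omega/x(K))$. So its field of
definition over $E$ has the form $x(K')$, where $E\subset K'\subset K$.

Let $y$ be a neighbor of $x$, and take $\sigma\in\Aut(\Omega/E)$ with
$\sigma x=y$. Then $\sigma Y_x=Y_y\subset Y_x$. The two sets have the
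same Hilbert polynomial, so they coincide. Hence $\sigma$ fixes $x(K')$
pointwise, that is, $x$ and $y$ agree on $K'$. This holds for all
neighbors, so $K'=E$. Since $Y_x$ is defined over $E$ and contains $x$,
we get $Y_x=F_\Omega$.

Choose any $x_0$, and let $k_1$ be the algebraic closure of $x_0(K)$ in
$\Omega$. Suppose that $x_j$ has been constructed, and that its closure
$Y$ over $k_1$ is different from $F$. Then $Y$ is not saturated, so
$\Gamma_i(y)\not\subset Y$ for some $i$ and some generic $y\in Y$. The
curves $\Gamma_i(y)$ belong to a flat family over an open subset of $F$
defined over $E$. On this subset, being contained in $Y$ is a closed
condition defined over $k_1$. Hence some component of $\Gamma_i(x_j)$ is
not contained in $Y$. Let $x_{j+1}$ be a point of this component that is
not algebraic over $k_1\cdot x_j(K)$. Its closure over $k_1$ is
irreducible and contains the component. So it contains $x_j$, and thus
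strictly contains $Y$. After at most $d$ steps we reach $F$.

\smallskip
\emph{Step 4: the multiplicity estimate.}
Let $u_1,\ldots,u_N$ be a basis of $V^m$ over $E$. Identify
$s=(s_1,\ldots,s_N)\in\Omega^N$ with the function $\sum s_lu_l$ on
$F_\Omega$. Choose a transcendence basis $t_1,\ldots,t_d$ of $K$ over
$E$. Let $\partial^\alpha$ be the corresponding partial derivatives, and
for a generic point $x$ put
$$
c_\alpha(s,x)=\sum_l s_l\cdot x(\partial^\alpha u_l).
$$
The space $W_j(x)$ of functions $s$ with multiplicity at least $j$ at
$x$ is given by the equations $c_\alpha(s,x)=0$ for $|\alpha|<j$. For a
derivation $\theta$ of $\Omega$ over $E$, applied to $s$ coordinatewise,
the chain rule gives
\begin{equation}\label{eq:chain}
\theta\big(c_\alpha(s,x)\big)=c_\alpha(\theta s,x)
+\sum_{i=1}^d\theta\big(x(t_i)\big)\,c_{\alpha+e_i}(s,x),
\end{equation}
where $e_i$ are the unit multi-indices. In particular,
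$\theta W_{j+1}(x)\subset W_j(x)$.

Put $b=4nm$, and let $y$ be a neighbor of $x$. We claim that
\begin{equation}\label{eq:propagation}
W_{b+j}(x)\subset W_j(y)\quad\text{for all } j\ge1.
\end{equation}
A function $s\in W_{b+1}(x)$ is the restriction of a section of $-amK_Z$
on $Z_\Omega$. If it does not vanish on a component $\Gamma$ of some
$\Gamma_i(x)$, then
$$
(b+1)\mult_x\Gamma\le-amK_Z\cdot\Gamma
\le2am\varepsilon\mult_x\Gamma\le b\mult_x\Gamma,
$$
which is absurd. This proves the case $j=1$. Assume
\eqref{eq:propagation} for some $j$, and let $s\in W_{b+j+1}(x)$. Then
$s$ and all $\theta s$ lie in $W_j(y)$. The values $\theta(y(t_i))$ can
be prescribed arbitrarily. So formula~\eqref{eq:chain} at the point $y$,
with $|\alpha|=j-1$, shows that $s\in W_{j+1}(y)$. The claim follows.

For the chain from Step~3 we obtain $W_{db+1}(x_0)\subset W_1(x_e)$. The
space $W_{db+1}(x_0)$ is defined over $x_0(K)$, and a non-zero function
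defined over this field cannot vanish at $x_e$. Hence
$W_{db+1}(x_0)=0$. So $N$ is at most the number $\binom{db+d}{d}$ of
equations defining this space.
\end{proof}

\begin{proposition}\label{proposition:tower}
Let $X$ be a rationally connected variety of dimension at most $n$ over
$\Bbbk$, and let $G\subset\Bir(X)$ be a finite group. Then there are
$G$-invariant fields
$$
\Bbbk=E_0\subset E_1\subset\ldots\subset E_s=\Bbbk(X)
$$
and $G$-invariant $E_{i-1}$-subspaces $V_i\subset E_i$ with the following
properties.
\begin{itemize}
\item[(i)] The field $E_{i-1}$ is algebraically closed in $E_i$, and
$E_i=E_{i-1}(V_i)$ has transcendence degree $d_i\ge1$ over it.
\item[(ii)] One has $\dim_{E_{i-1}}V_i^m\le(14nm)^{d_i}$ for all
$m\ge1$.
\item[(iii)] The projective variety $F_i\subset\P(V_i^\vee)$ over
$E_{i-1}$ defined by $V_i$ has degree at most $(4n^2)^{d_i}$.
\end{itemize}
\end{proposition}

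\begin{proof}
Assume that $\dim X>0$. As in \cite[\S7]{PS}, regularize the action of
$G$ and run the equivariant Minimal Model Program. By
\cite[Corollary~1.3.3]{BCHM} it gives a $G$-Mori fiber space. Apply
Lemma~\ref{lemma:Fano} to its generic fiber to get the top step
$E\subset\Bbbk(X)$ of the tower. The bound in Lemma~\ref{lemma:Fano} is
at most $\big(\mathrm{e}(4nm+1)\big)^d\le(14nm)^d$. Its leading term in
$m$ shows that the degree is at most $(4nd)^d$. Finally, $E$ is the
function field of a rationally connected variety of smaller dimension,
so we can proceed by induction.
\end{proof}

For a subgroup $H\subset G$, let $H_i$ be the group of automorphisms of
$E_i$ induced by the elements of $H$ that act trivially on $E_{i-1}$.
Then $|H|=\prod|H_i|$. The group $H_i$ acts linearly on $V_i$ and
faithfully on $F_i$.

\begin{remark}\label{remark:weights}
Let $A\subset G$ be abelian, and let $\hat A_i$ be the group of
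characters $A_i\to\bar\Bbbk^*$, written additively. Let
$S_i\subset\hat A_i$ be the set of characters that occur in
$V_i\otimes_\Bbbk\bar\Bbbk$. It is invariant under
$\Gal(\bar\Bbbk/\Bbbk)$ and under the normalizer of $A$ in $G$. The
differences of its elements generate $\hat A_i$, because $A_i$ acts
faithfully on $F_i$. Since $E_i\otimes_\Bbbk\bar\Bbbk$ is a field, a
product of eigenvectors is a non-zero eigenvector. So the set $mS_i$ of
sums of $m$ elements of $S_i$ satisfies
$$
|mS_i|\le(14nm)^{d_i}.
$$
\end{remark}

\section{Nilpotent groups acting on places}
\label{section:places}

In this section $\Bbbk$ is algebraically closed. All fields are finitely
generated over $\Bbbk$, and all groups act trivially on $\Bbbk$. A
\emph{place} is a valuation that is trivial on $\Bbbk$ and has residue
field $\Bbbk$, considered up to equivalence. We use two standard facts
(see \cite[Chapter~VI]{ZS}). A place has at least one and at most $e$
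extensions to a field extension of degree $e$, and they are all places.
A finite group of automorphisms of a field that fixes a place preserves
its values and is abelian, being a tame inertia group.

Let $K\supset E$ be an extension of transcendence degree $d$. By a
\emph{linear system} on $K/E$ we mean a non-zero finite-dimensional
$E$-subspace $V$ of a one-dimensional $K$-vector space, such that $K$ is
finite over the field of ratios $E(V)$. On a suitable normal projective
model of $K$ over $E$ it defines a base point free divisor $L$. We put
$\deg(V,K/E)=L^d$. For $d=0$ this number is $[K:E]$. If $V_0\subset V$
is a non-zero subspace and $K_0=E(V_0)$, then
\begin{equation}\label{eq:degrees}
\deg(V_0,K_0/E)\cdot\deg(K_0V,K/K_0)\le\deg(V,K/E).
\end{equation}
Indeed, let $L_0$ be the base point free divisor defined by $V_0$ on a
common model, and let $d_0$ be the transcendence degree of $K_0$ over
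$E$. The left hand side equals $L_0^{d_0}\cdot L^{d-d_0}$. Both divisors
are nef and $L-L_0$ is effective, so this is at most $L^d$.

We say that a group \emph{acts on} $(V,K/E)$ if it acts on $K$
preserving $E$, and acts semilinearly on the line $KV$ preserving $V$.
The action need not be faithful. An element of finite order that acts
trivially on $K$ multiplies $V$ by a root of unity.

\begin{lemma}\label{lemma:places}
Let $P$ be a finite nilpotent group. Let $p\ge2$ be an integer such that
the Sylow $\ell$-subgroups of $P$ are abelian for all primes $\ell>p$.
Suppose that $P$ acts on $(V,K/E)$, where $d\ge1$, and fixes a place
$\nu$ of $E$. Put $\delta=\deg(V,K/E)$. Then $\nu$ extends to a place of
$K$ whose $P$-orbit has at most $p^{2d-1}\delta^2$ elements.
\end{lemma}

\begin{proof}
We use induction on $d$, and for a given $d$ induction on $\delta$. Let
$E'$ be the algebraic closure of $E$ in $K$, and put $e=[E':E]$. If
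$e>1$, extend $\nu$ to $E'$ and pass to the stabilizer of this
extension, which has index at most $e$. Since
$\deg(E'V,K/E')=\delta/e$, we conclude by induction. So assume that
$E'=E$. Then $V$ defines a non-degenerate geometrically integral
variety of dimension $d$ and degree at most $\delta$, so that
$\dim V\le\delta+d$.

We first make the following observation.
\begin{itemize}
\item[$(*)$] If $V$ is a direct sum of $E$-lines, each invariant under a
subgroup $H\subset P$, then $\nu$ extends to a place of $K$ whose
$H$-orbit has at most $\delta$ elements.
\end{itemize}
Indeed, choose vectors $v_0,\ldots,v_d$ in these lines so that the
ratios $t_i=v_i/v_0$ are algebraically independent over $E$. An element
$h\in H$ multiplies $t_i$ by some $a\in E^*$, and $\nu(a)=0$ because $h$
has finite order. Therefore $H$ fixes the place of $E(t_1,\ldots,t_d)$
that sends $\sum a_\alpha t^\alpha$ to the lexicographically least pair
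$(\alpha,\nu(a_\alpha))$ with $a_\alpha\neq 0$. By~\eqref{eq:degrees}
the degree of $K$ over this field is at most $\delta$, and $(*)$
follows.

\smallskip
\emph{Case 1: every element of $P$ that acts trivially on $E$ also acts
trivially on $K$.}
Let $(O,\mathfrak m)$ be the valuation ring of $\nu$. Choose a
$P$-invariant finitely generated $O$-module $\Lambda\subset V$ spanning
$V$. It is free. The surjection $\Lambda\to\Lambda/\mathfrak m\Lambda$
of $\Bbbk[P]$-modules splits. Hence $V=E\otimes_\Bbbk W$ for a
$P$-invariant $\Bbbk$-subspace $W\subset V$.

Since $P$ fixes $\nu$, its commutators act trivially on $E$, and thus on
$K$. So they act on $W$ by scalars. Let $\bar P$ be the image of $P$ in
$\GL(W)$, and let $\bar H$ be a maximal abelian subgroup of $\bar P$. It
is normal. An element of $\bar P$ that fixes some weight of $\bar H$ in
$W$ commutes with $\bar H$, and so belongs to $\bar H$. Thus
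$[\bar P:\bar H]\le\dim W$. Applying $(*)$ to the preimage of $\bar H$,
we get a $P$-orbit of size at most
$(\delta+d)\delta\le p^{2d-1}\delta^2$.

\smallskip
\emph{Case 2: some element of $P$ acts trivially on $E$ but not on $K$.}
The image of $P$ in $\Aut(K)$ is nilpotent, so it has a central element
of prime order $\ell$ that acts trivially on $E$. Lift it to an element
$z$ of the Sylow $\ell$-subgroup of $P$. Then $z$ acts on $V$ by a
diagonalizable $E$-linear map. The element $z^\ell$ and the commutators
$[g,z]$ act on $V$ by roots of unity. So $g\mapsto[g,z]$ defines a
character of $P$ of order dividing $\ell$, which is trivial if
$\ell>p$. Its kernel $H$ has index at most $\min\{\ell,p\}$ and
preserves each eigenspace of $z$.

If all eigenspaces are lines, then $(*)$ gives a $P$-orbit of size at
most $p\delta$. Otherwise choose an eigenspace $V_0$ of dimension at
least $2$. The field $K_0=E(V_0)$ has transcendence degree $d_0\ge1$
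over $E$. Let $\delta_0$ and $\delta_1$ be the two factors on the left
of~\eqref{eq:degrees}.

Suppose that $d_0=d$. Since $z$ acts trivially on $K_0$, we have
$\delta_1=[K:K_0]\ge\ell$, and so $\delta_0<\delta$. Apply the induction
hypothesis to the action of $H$ on $(V_0,K_0/E)$, and extend the
resulting place to $K$. The size of its $P$-orbit is at most
$$
\ell\cdot p^{2d-1}\delta_0^2\cdot\delta_1\le p^{2d-1}\delta^2.
$$

Suppose that $d_0<d$. Apply the induction hypothesis first to $H$ acting
on $(V_0,K_0/E)$, and then to the stabilizer of the resulting place
acting on $(K_0V,K/K_0)$. We get a $P$-orbit of size at most
$$
p\cdot p^{2d_0-1}\delta_0^2\cdot p^{2(d-d_0)-1}\delta_1^2
\le p^{2d-1}\delta^2.
$$
This completes the proof.
\end{proof}

\section{Abelian subgroups}
\label{section:abelian}

In this section $X$ is a rationally connected variety of dimension
$n\ge1$ over $\Bbbk$.

\begin{proposition}\label{proposition:index}
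Every finite group $G\subset\Bir(X)$ has an abelian subgroup of index at
most $(n+1)^{Cn}$.
\end{proposition}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed. Every section $H$ of
$G$ acts faithfully on a quotient of $X$ by a finite group, which is
again rationally connected of dimension $n$. Take the tower of
Proposition~\ref{proposition:tower} for this action. We check the
assumptions of Lemma~\ref{lemma:groups} with $J=(n+1)^{Cn}$.

(a) By \cite[Corollary~9]{KZ}, an abelian $\ell$-group acting faithfully
on a rationally connected $n$-fold has rank at most $n\ell/(\ell-1)$.

(b) By \cite[Theorem~2.2]{Xu}, an $\ell$-group acting faithfully on a
rationally connected $n$-fold is abelian if $\ell>n+1$. So for a
nilpotent group $H$ we can apply Lemma~\ref{lemma:places} with $p=n+1$
to the steps of the tower one after another, each time passing to the
stabilizer of the place obtained. This gives a place of $E_s$ whose
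stabilizer has index at most $\big(4n^2(n+1)\big)^{2n}$. This stabilizer
is abelian.

(c) Since $A$ is semisimple, it is isomorphic to $\bigoplus A_i$ as a
$Q$-module. So it is enough to show that the image $Q'$ of $Q$ in
$\Aut(\hat A_i)$ has order at most $(n+1)^{Cd_i}$. Assume that
$Q'\ne1$. Choose surjections $\pi_j\colon\hat A_i\to M_j$ onto
irreducible modules, $1\le j\le t$, so that the kernels $Q^j$ of the
actions of $Q'$ on $M_1\oplus\ldots\oplus M_j$ satisfy
$$
Q'=Q^0\supsetneq Q^1\supsetneq\ldots\supsetneq Q^t=1.
$$
By Remark~\ref{remark:weights} there are $s_j,s_j'\in S_i$ with
$\pi_j(s_j)\ne\pi_j(s_j')$. For each $j$ choose one of these two
elements, independently and with equal probabilities. Let
$\chi\in tS_i$ be the sum of the chosen elements. Then each event
$\pi_j(\chi)\ne0$ has probability at least $1/2$.

Since $Q'$ is abelian, an element that fixes a non-zero vector of $M_j$
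acts trivially on $M_j$. Hence the size of the orbit of $\chi$ is at
least the product of the indices $[Q^{j-1}:Q^j]$ over all $j$ with
$\pi_j(\chi)\ne0$. Taking the expectation of the logarithm, we find an
orbit in $tS_i$ with at least $|Q'|^{1/2}$ elements. Therefore
$$
2^t\le|Q'|\le|tS_i|^2\le(14nt)^{2d_i}.
$$
It follows that $t\le Cn\log(n+1)$, and so $|Q'|\le(n+1)^{Cd_i}$.
\end{proof}

Now we come to the arithmetic part of the argument.

\begin{proposition}\label{proposition:abelian}
If $D(\Bbbk)\le D$, then every finite abelian group $A\subset\Bir(X)$
satisfies
$$
|A|\le\big(Cn^2\log(n+1)\,w(D)\big)^n.
$$
\end{proposition}

\begin{proof}
Take the tower of Proposition~\ref{proposition:tower} for the group $A$.
It is enough to prove the same bound for each $A_i$, with the exponent
$d=d_i$ in place of $n$. Assume that $A_i\ne1$, and put $T=S_i-S_i$. By
Remark~\ref{remark:weights} the set $T$ generates $\hat A_i$, and it is
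invariant under the Galois group and under the change of sign.

Choose generators $\chi_1,\ldots,\chi_r\in T$ of $\hat A_i$ so that the
order $N_j$ of $\chi_j$ modulo $\langle\chi_1,\ldots,\chi_{j-1}\rangle$
is at least $2$. Then $\prod N_j=|A_i|$. The Galois group acts on
$\hat A_i$ through the cyclotomic character, whose image in
$(\Z/N_j\Z)^*$ has index at most $D$. Apply Lemma~\ref{lemma:subsums} to
the group generated by this image and $-1$. We get a sequence of
elements of $T\cap\langle\chi_j\rangle$ whose subsums represent all
$N_j$ classes of multiples of $\chi_j$ modulo
$\langle\chi_1,\ldots,\chi_{j-1}\rangle$. Joining these sequences, we
obtain a sequence
$$
s_1-s_1',\ \ldots,\ s_m-s_m',\qquad s_l,s_l'\in S_i,\qquad
m\le C\frac{\mu}{\log\mu}\log|A_i|,
$$
whose subsums cover $\hat A_i$. Adding $s_1'+\ldots+s_m'$ to any subsum
gives an element of $mS_i$. Hence $mS_i=\hat A_i$, and
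$|A_i|\le(14nm)^d$ by Remark~\ref{remark:weights}.

Write $|A_i|=\mu^{du}$. Then $m\le C\mu du$, so that
$$
\mu^u\le Cn^2\mu u.
$$
Since $\mu\ge16$, this forces $u\le C\log(n+1)$. Substituting this into
the right hand side, we get
$|A_i|^{1/d}\le Cn^2\log(n+1)\,w(D)$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:main}

We start with the standard toric examples. Let $\tau(\Bbbk)$ be the
largest $N$ such that $\zeta_N+\zeta_N^{-1}\in\Bbbk$. If
$D(\Bbbk)\le D$, then $\tau(\Bbbk)\le w(D)$. Equality holds for the real
subfield of $\Q(\zeta_{w(D)})$, which has degree at most $D$.

\begin{lemma}\label{lemma:lower}
If $D(\Bbbk)$ is finite, then $b(\P^n_\Bbbk)\ge f(n)\,\tau(\Bbbk)^n$.
\end{lemma}

\begin{proof}
Put $N=\tau(\Bbbk)$. Let $T$ be the split one-dimensional torus if
$\zeta_N\in\Bbbk$, and the norm one torus of the quadratic extension
$\Bbbk(\zeta_N)\supset\Bbbk$ otherwise. Then $T$ is rational over
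$\Bbbk$, and its $N$-torsion points are defined over $\Bbbk$. So for
every finite subgroup $W\subset\GL_n(\Z)$ the group
$(\Z/N\Z)^n\rtimes W$ acts faithfully on $T^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The lower bound in~(i) follows from Lemma~\ref{lemma:lower}, since the
signed permutation matrices show that $f(n)\ge2^n\,n!$. The upper bound
follows from Propositions~\ref{proposition:index}
and~\ref{proposition:abelian}.

To prove~(ii), let $G\subset\Bir(X)$ be finite. It acts on $X_{\nun}$ by
\cite[Theorem~IV.5.5]{Kollar}, and its image in $\Bir(X_{\nun})$ has
order at most $b(X_{\nun})$. The kernel acts faithfully on the generic
fiber. This fiber is a rationally connected variety of dimension $r$
over $\Bbbk(X_{\nun})$, and $D(\Bbbk(X_{\nun}))=D(\Bbbk)$. Now
apply~(i).
\end{proof}

Corollary~\ref{corollary:Q} is the case $D=1$ of
Theorem~\ref{theorem:main}(i).

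\begin{proof}[Proof of Corollary~\ref{corollary:growth}]
By Theorem~\ref{theorem:main}(ii) and~\eqref{eq:w} we may assume that
$X$ is not uniruled. By \cite[\S3, \S4]{PS}, the variety $X_{\bar\Bbbk}$
has a $\Q$-factorial projective model $Y$ all of whose birational
selfmaps are isomorphisms in codimension one, and the group of Weil
divisors on $Y$ modulo algebraic equivalence is finitely generated. A
selfmap that acts trivially on this group takes an ample divisor to an
ample one, so it is biregular. Automorphisms that fix an ample class
form an algebraic group. Since $Y$ is not uniruled, the identity
component $A$ of this group is an abelian variety, and $\dim A\le n$.

The varieties $Y$ and $A$, the action, and the birational map to $X$ are
defined over a number field $\Bbbk'\supset\Bbbk$. By Minkowski's bound
for finite groups of integral matrices, every finite subgroup of
$\Bir(X_L)$ has a subgroup contained in $A(L\Bbbk')$ whose index is
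bounded in terms of $X$. A theorem of D.\,Masser (see the introduction
of~\cite{HR}) says that a fixed abelian variety $A$ over a number field
has at most $c_A\big(e\log(e+1)\big)^{\dim A}$ torsion points over any
extension of degree $e$. The assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{theorem:exact}}
\label{section:exact}

The point is that only toric steps of the tower can carry groups of the
largest order of magnitude.

\begin{lemma}\label{lemma:toric}
In the notation of Proposition~\ref{proposition:tower}, suppose that
$D(\Bbbk)\le D$, and put $d=d_i$. Then
$$
|G_i|\le\max\big\{f(d)\,\tau(\Bbbk)^d,\ c(n)\,w(D)^{d-1}\big\}.
$$
\end{lemma}

\begin{proof}
Put $E=E_{i-1}$. The group $G_i$ acts faithfully on a rationally
connected variety with function field $E_i$. By
Proposition~\ref{proposition:index} it has a normal abelian subgroup $A$
of index at most $c(n)$. Let $\Delta$ be the group of projective
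transformations that preserve $F_i$ and are induced by linear maps that
are scalar on each weight space of $A$ in $V_i\otimes_E\bar E$. This
algebraic group is defined over $E$, contains $A$, and is normalized by
$G_i$. Its identity component $T$ is a torus acting faithfully on $F_i$,
so $\dim T\le d$.

The variety $F_i$ is cut out set-theoretically by forms of degree
$\deg F_i$. So $\Delta$ is the stabilizer of the space of such forms in
a diagonal torus. Using Pl\"ucker coordinates, we see that $\Delta$ is
the common kernel of a set of characters of the diagonal torus whose
exponents are bounded in terms of $\dim V_i$ and $\deg F_i$. These two
numbers are at most $c(n)$. Hence $\Delta$ has at most $c(n)$
components, and
$$
[G_i:G_i\cap T]\le c(n).
$$

The torus $T$ splits over an extension of $E$ of degree at most $f(n)$.
Since $\Bbbk$ is algebraically closed in $E$, the number $M$ of roots of
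unity in this extension satisfies $\varphi(M)\le f(n)D$. So
$M\le c(n)w(D)$ by~\eqref{eq:w}. The group $G_i\cap T\subset T(E)$
embeds into $(\Z/M\Z)^d$. If it does not contain $(\Z/N\Z)^d$ for any
$N\ge3$, then its order is at most $2M^{d-1}$, and we are done.

Otherwise $\dim T=d$, and all $N$-torsion points of $T$ are defined over
$E$ for some $N\ge3$. Then every element of $\Gal(\bar E/E)$ acts on the
cocharacter lattice $\Lambda$ of $T$ by a matrix of finite order that is
scalar modulo $N$. Conjugation by this matrix is an automorphism of
$\operatorname{End}(\Lambda)$ of finite order that is trivial modulo
$N$. By Minkowski's lemma it is trivial, so the matrix equals $\pm1$.
Thus $T\simeq T_1^d$ for a one-dimensional torus $T_1$ over $E$. If
$T_1(E)$ has a point of order $N'$, then
$\zeta_{N'}+\zeta_{N'}^{-1}$ lies in $E$, and hence in $\Bbbk$. Finite
subgroups of $T_1(E)$ are cyclic, so $|G_i\cap T|\le\tau(\Bbbk)^d$.

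Finally, $T$ has a dense orbit on $F_i$. An element of $G_i$ that
commutes with $T$ acts on this orbit by a translation, so it lies in
$T$. Hence $G_i/(G_i\cap T)$ embeds into $\GL_d(\Z)$, and
$|G_i|\le f(d)\,\tau(\Bbbk)^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:exact}]
Recall that $\tau(\Bbbk)\le w(D)$. If $D$ is so large that
$w(D)\ge c(n)$, then Lemma~\ref{lemma:toric} gives
$|G_i|\le f(d_i)\,w(D)^{d_i}$ for every $i$. Block diagonal matrices
show that $\prod f(d_i)\le f(n)$. Thus $|G|\le f(n)\,w(D)^n$. Together
with Lemma~\ref{lemma:lower} this proves~(i).

Let $\Bbbk=\Q(\zeta_N)$, where $N\ge6$ is even. If
$\zeta_M+\zeta_M^{-1}\in\Bbbk$, then comparing conductors shows that
either $M$ divides $N$, or $M\le6$. So $\tau(\Bbbk)=N$. Put
$D=\varphi(N)$. Then $w(D)\le CN\log\log N$ by~\eqref{eq:w}. So for
large $N$ one has $c(n)\,w(D)^{d-1}\le N^d$ for all $1\le d\le n$.
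Now~(ii) follows in the same way as~(i).
\end{proof}

\section{Discussion}
\label{section:discussion}

Theorem~\ref{theorem:exact} answers Question~\ref{question:Serre}
exactly when $D$ is large compared to $n$. In the opposite range we
determine the logarithm of the answer only up to a constant factor.

\begin{question}\label{question:constant}
Is it true that $B(n,D)\le C^n\,n!\cdot w(D)^n$ for all $n$ and $D$?
\end{question}

The formula of Theorem~\ref{theorem:exact}(i) does not hold for all $D$.
Indeed, the symmetric group $\mathrm S_4$ acts on the conic
$x^2+y^2+z^2=0$ over $\Q$. So $B(n,1)\ge24^n\,n!$, which exceeds
$6^nf(n)$ for large $n$.

We are unable to answer Question~\ref{question:constant} even for $D=1$.
A positive answer would imply that if $\mathrm S_m$ acts faithfully on a
unirational $n$-fold over $\Q$, then $m\le n+O(n/\log n)$. Hence the
essential dimension of $\mathrm S_m$ over $\Q$ (see~\cite{BR}) would be
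asymptotic to $m$. The lower bounds for it that are known to us are
asymptotic to $m/2$.

\begin{question}
Can one bound the factor $b(X_{\nun})$ in Theorem~\ref{theorem:main}(ii)
explicitly in terms of the degree of a projective model of $X$, the
number $D(\Bbbk)$, and the number of rational torsion points of the
Albanese variety of $X$?
\end{question}

Some invariant of $X$ other than its dimension is needed here, because
the orders of finite groups acting on curves over $\Q$ are unbounded.

\end{document}
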